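# Endpoint and full-range Kakeya–Nikodym bounds for eigenfunctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $L^4$ Kakeya–Nikodym inequality of Blair and Sogge on compact surfaces with no loss, removing the logarithm from the best known bound. We also show that the $L^4$ norm of an eigenfunction is determined, up to constants, by its $L^2$ masses on balls of radius $\lambda^{-1/2}$. In dimensions $n\ge3$ we prove the Blair–Sogge inequality without loss in the full range $p>2n/(n-1)$, on every compact manifold. In fact we obtain a larger power of the Kakeya–Nikodym norm, which is optimal up to the endpoint for $p$ outside an explicit interval.

## 1. Introduction

Let $(M,g)$ be a smooth compact Riemannian manifold without boundary, of dimension $n\ge2$. Let $-\Delta_ge_\lambda=\lambda^2e_\lambda$, with $\|e_\lambda\|_2=1$ and $\lambda\ge1$. Put
$$\delta=\lambda^{-1/2},\qquad \kappa=\sup_{\gamma}\int_{\mathcal T_\delta(\gamma)}|e_\lambda|^2\,dV,\qquad p_c=\frac{2(n+1)}{n-1},$$
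where $\mathcal T_\delta(\gamma)$ is the $\delta$-neighbourhood of a unit-length geodesic $\gamma$. Since $O(\delta^{1-n})$ such tubes cover $M$, we have $\delta^{n-1}\lesssim\kappa\le1$.

For $2\le p\le p_c$ we consider the inequality
$$\|e_\lambda\|_{L^p(M)}^p\le C\,\lambda^{(n-1)(p-2)/4}\,\kappa^{\beta},\tag{1.1}$$
with $C$ independent of $\lambda$ and $e_\lambda$. We call it $\mathrm{KN}(p,\beta)$. It gets stronger as $\beta$ increases, and $\mathrm{KN}(p,0)$ is Sogge's estimate [S1].

### Previous results

The first bounds of this type are due to Bourgain [B] and Sogge [S2]. To our knowledge, the best results so far are the following; see also the recent account in [Bl].

* For $n=2$, Blair and Sogge [BS1, Theorem 1] proved $\mathrm{KN}(4,1)$ with tubes of width $\lambda^{-1/2+\varepsilon_0}$, $\varepsilon_0>0$. They posed the endpoint $\varepsilon_0=0$ as a problem. In [BS2] they obtained $\mathrm{KN}(4,1)$ with an extra factor $(\log\lambda)^2$.
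* For all $n$, [BS2] proves
$$\mathrm{KN}\big(p,\tfrac12(p_c-p)\big)\tag{1.2}$$
for $2(n+2)/n<p<p_c$. For $n\ge3$ it raises the question of the range $2n/(n-1)\le p\le 2(n+2)/n$.
* For $n\ge3$, Gao, Wu and Xi [GWX] proved (1.2) with an extra factor $\lambda^\varepsilon$ for $p\ge 2\frac{3n+1}{3n-3}$. In constant curvature their range is $p\ge2\frac{3n+2}{3n-2}$.

### New results

Define
$$\beta^*(p)=\min\Big\{\frac{p-2}{2},\ \frac{n-1}{2}(p_c-p)\Big\}.$$
The examples in §6 show that $\mathrm{KN}(p,\beta)$ cannot hold on all $M$ if $\beta>\beta^*(p)$.

**Theorem 1.** *If $n=2$, then*
$$\|e_\lambda\|_{L^4(M)}^4\ \approx\ \int_M\Big(\lambda\int_{B(x,\lambda^{-1/2})}|e_\lambda|^2\,dV\Big)^2dV(x)\ \lesssim\ \lambda^{1/2}\kappa,$$
*with constants depending only on $(M,g)$. Consequently $\mathrm{KN}(p,\beta^*(p))$ holds for all $2\le p\le6$.*

Thus the main theorem of [BS1] holds with $\varepsilon_0=0$.

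For $n\ge3$ set
$$p_1=\frac{2(n+3)}{n+1},\qquad p_2=\frac{2(n^2+n+2)}{n^2-n+2},$$
so that $\frac{2n}{n-1}\le p_1<\frac{2(n+2)}n<p_2<p_c$. Let $\beta_n$ be the continuous function that equals $\beta^*$ on $[2,p_1]\cup[p_2,p_c]$ and is affine on $[p_1,p_2]$.

**Theorem 2.** *If $n\ge3$ and $2\le p\le p_c$, then $\mathrm{KN}(p,\beta)$ holds for every $\beta<\beta_n(p)$. In particular, (1.2) holds without loss for all $2n/(n-1)<p\le p_c$.*

No factor $\lambda^\varepsilon$ appears, and (1.2) is false in general for $p<2n/(n-1)$. On $[p_2,p_c)$ the exponent $\beta_n$ is $n-1$ times the one in (1.2). For $n=3$,
$$\beta_3(p)=\min\{\tfrac p2-1,\ \tfrac12,\ 4-p\}.$$
For example, Hecke–Maass forms on compact arithmetic congruence hyperbolic 3-manifolds satisfy $\kappa\lesssim_\varepsilon\lambda^{-1/10+\varepsilon}$, by a theorem of Hou (see [GWX, §1.2]). Theorem 2 then gives $\|e_\lambda\|_3\lesssim_\varepsilon\lambda^{3/20+\varepsilon}$, where [GWX] has the exponent $37/240$.

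For $n\ge3$ we do not determine the best exponent when $p_1<p<p_2$, and we do not reach $\beta=\beta_n(p)$. Our theorems concern the physical-space quantity $\kappa$. They do not conflict with the optimality statements of [GWX], which concern a smaller, microlocal norm.

### Method and credits

The proofs in [BS1, BS2, GWX] pass through microlocal norms. These record only the waves travelling along a tube, whereas $\kappa$ also records the waves crossing it. We keep this information by bounding the wave-packet square function pointwise by a local average of $|e_\lambda|^2$ (Lemma 4).

For $n=2$ we combine this with a lossless variable-coefficient form of the Fefferman–Córdoba $L^4$ argument [F, C]. For $n\ge3$ we use the Whitney decomposition of [TVV], Tao's bilinear theorem [T], and a weighted form of refined decoupling.

Refined decoupling is due to Guth–Iosevich–Ou–Wang [GIOW] and, independently, Du–Zhang. See [ILX] for variable coefficients and [CLPY] for a weighted formulation. It was applied to this problem in [GWX]. We derive the form we need from [BD], freezing coefficients as in [BHS]. The exponent $p_1$ is the one suggested by the Euclidean weighted estimate of [CIW].

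Throughout, $\lambda$ may be assumed large, and $\langle x\rangle=(1+|x|^2)^{1/2}$. Implicit constants never depend on $\lambda$ or $e_\lambda$.

## 2. A phase-space density

Let $P=\sqrt{-\Delta_g}$, and let $\Phi_t$ be the Hamiltonian flow of $|\xi|_g$. Fix a small $\ell_1>0$ and use normal coordinates on $B(y_*,2\ell_1)$ about a point $y_*\in M$. We use two standard facts, valid for a sufficiently small $\ell_0\ll\ell_1$ independent of $y_*$.

**The parametrix** ([S3, §4.1], [Z, §10.2]). Let $\chi_1\in C_0^\infty((\frac12,2))$ with $\chi_1(1)=1$. If $|t|\le3\ell_0$ and $\operatorname{supp}\psi\subset B(0,\ell_0)$, then
$$e^{-itP}\chi_1(P/\lambda)\psi(x)=\lambda^n\!\int e^{i\lambda S(t,x,\xi)}\alpha(t,x,\xi)\hat\psi(\lambda\xi)\,d\xi+O(\lambda^{-\infty})\|\psi\|_2.\tag{2.1}$$
Here $\alpha$ is bounded in $C^\infty$ and supported where $|x|<\ell_1/2$ and $|\xi|\approx1$. The phase generates the flow, so $\Phi_t(\nabla_\xi S,\xi)=(x,\nabla_xS)$, and $\|\partial_x\partial_\xi S-I\|\le\frac12$.

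**The reproducing formula** ([S3, Lemma 5.1.3]). We have
$$e_\lambda(x)=\lambda^{\frac{n-1}2}\int_M e^{i\lambda d(x,y)}a_0(x,y)e_\lambda(y)\,dV(y)+O(1),\tag{2.2}$$
where $a_0$ is bounded in $C^\infty$ and supported where $c\ell_0\le d(x,y)\le\ell_0$.

Let $\chi_0\in C_0^\infty(B(0,\ell_1))$ equal $1$ on $B(0,\ell_1/2)$, and regard $f=\chi_0e_\lambda\sqrt{\det g}$ as a function on $\mathbb R^n$. We may assume $f\ne0$. For $b\in\mathcal S(\mathbb R^n)$ and $w=(z,\zeta)\in\mathbb R^{2n}$, put
$$V_b(w)=\int f(z+\delta y)\,e^{-iy\cdot\zeta/\delta}\,b(y)\,dy.$$
Fix a real $g_0\in C_0^\infty$ with $\|g_0\|_2=1$, write $V=V_{g_0}$, and define
$$H(w)=\delta^{-2n}\!\int|V(w')|^2\Big\langle\frac{w-w'}\delta\Big\rangle^{-10n}dw',\qquad D(x)=\delta^{-n}\!\int|f(y)|^2\Big\langle\frac{x-y}\delta\Big\rangle^{-9n}dy.$$

**Lemma 3.**

(a) *$H>0$, and $H(w)\approx H(w')$ if $|w-w'|\lesssim\delta$.*

(b) *$|V_b(w)|^2\lesssim H(w)$, uniformly for $b$ in a bounded subset of $\mathcal S$.*

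(c) *$\delta^{-n}\int H(x,\zeta)\,d\zeta\lesssim D(x)$.*

(d) *If $w=(z,\zeta)$ is a unit covector with $|z|\le\ell_0/2$, and $|t|\le3\ell_0$, then $H(w)\lesssim H(\Phi_tw)+\delta^{9n}$.*

*Proof.* Part (a) is immediate. The inversion formula for the short-time Fourier transform gives
$$|V_b(w)|\lesssim\delta^{-2n}\int|V(w')|\,\langle(w-w')/\delta\rangle^{-10n}dw',$$
because the short-time Fourier transform of a Schwartz function is Schwartz. Cauchy–Schwarz gives (b). By Plancherel,
$$\delta^{-n}\int|V(z,\zeta)|^2d\zeta=(2\pi)^n\int|f(z+\delta y)|^2g_0(y)^2dy.$$
This gives (c), and also $\int|V|^2dw\lesssim\delta^n$.

For (d), we first show that, for a small fixed $c>0$,
$$|V(w')|^2\lesssim H(\Phi_tw')+O(\lambda^{-\infty})\qquad\text{if }|w'-w|\le c.\tag{2.3}$$
Write $w'=(z_0,\zeta_0)$ and $\Phi_tw'=(z_t,\zeta_t)$, and let
$$\psi(y)=\delta^{-n}e^{i\lambda\zeta_0\cdot(y-z_0)}g_0((y-z_0)/\delta).$$
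Since $Pe_\lambda=\lambda e_\lambda$,
$$|V(w')|=|(e_\lambda,\psi)_{L^2(M)}|=|(e_\lambda,e^{-itP}\chi_1(P/\lambda)\psi)_{L^2(M)}|.$$
In (2.1) substitute $x=z_t+\delta y$ and $\xi=\zeta_0+\delta\eta$. At $(t,z_t,\zeta_0)$ we have $\nabla_\xi S=z_0$ and $\nabla_xS=\zeta_t$. So the main term is a unimodular constant times $\delta^{-n}e^{i\zeta_t\cdot y/\delta}b(y)$, where
$$b(y)=\int e^{iq(y,\eta)}\alpha(t,z_t+\delta y,\zeta_0+\delta\eta)\,\hat g_0(\eta)\,d\eta.$$
Here $q$ is $\lambda$ times the remainder in the first-order Taylor expansion of $S(t,\cdot,\cdot)$ at $(z_t,\zeta_0)$.

On the support of the integrand, $\nabla q=O(|y|+|\eta|)$ and all higher derivatives of $q$ are bounded. The vector $Z(y)=\nabla_\eta q(y,0)$ satisfies $|Z(y)|\ge|y|/2$, and every $\eta$-derivative of $q-\eta\cdot Z(y)$ of positive order is $O(\langle\eta\rangle)$. Integrating by parts against $e^{i\eta\cdot Z(y)}$ shows that $b$ lies in a bounded subset of $\mathcal S$. Thus $|V(w')|=|V_{\bar b}(\Phi_tw')|+O(\lambda^{-\infty})$, and (b) gives (2.3).

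The region $|w'-w|>c$ contributes $O(\delta^{9n})$ to $H(w)$. On the remaining region use (2.3) and substitute $w''=\Phi_tw'$. This map is Lipschitz there and preserves volume, so
$$H(w)\lesssim\delta^{-2n}\int H(w'')\langle(\Phi_tw-w'')/\delta\rangle^{-10n}dw''+\delta^{9n}.$$
Since $\langle\cdot\rangle^{-10n}*\langle\cdot\rangle^{-10n}\lesssim\langle\cdot\rangle^{-10n}$ on $\mathbb R^{2n}$, this proves (d). ∎

## 3. The square function

### Local geometry

Let $c\ell_0\le d(x_*,y_*)\le\ell_0$, and choose the normal coordinates at $y_*$ so that $x_*$ lies on the positive $x_n$-axis. Take small concentric convex geodesic balls $X\Subset X'$ about $x_*$. Then take $Y=(-c_0,c_0)^n$ with $c_0$ sufficiently small.

For fixed $|s|<c_0$ and $\omega\in\mathbb R^{n-1}$ near $0$, put
$$\varphi(x,\omega)=d(x,(\omega,s)),\qquad\Theta(x,\omega)=-\nabla_yd(x,y)\big|_{y=(\omega,s)}.$$
Thus $\Theta$ is the initial unit covector of the geodesic from $(\omega,s)$ to $x$, and
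$$\Phi_{\varphi(x,\omega)}\big((\omega,s),\Theta(x,\omega)\big)=(x,\nabla_x\varphi(x,\omega)).\tag{3.1}$$
All statements below are uniform in $s$.

For each $\omega_0$, the functions
$$(v,t)=(\partial_\omega\varphi(x,\omega_0),\ \varphi(x,\omega_0))$$
are geodesic polar coordinates about $(\omega_0,s)$ on a neighbourhood of $\overline{X'}$, with uniform bounds. We call them the *$\omega_0$-coordinates*, and we call their $t$-lines *$\omega_0$-rays*. The covector $\Theta(\cdot,\omega_0)$ is a smooth function of $v$ alone.

The slice $\{y_n=s\}$ is transversal to the geodesics from $x$, so $\omega\mapsto\nabla_x\varphi(x,\omega)\in S_x^*M$ is uniformly bi-Lipschitz. In the $\omega_0$-coordinates, Gauss' lemma gives
$$\partial_t\varphi(x,\omega)=1-\tfrac12|\nabla_x\varphi(x,\omega)-\nabla_x\varphi(x,\omega_0)|_g^2.$$
Therefore
$$\partial_t\partial_\omega^2\varphi(x,\omega)\le-cI\tag{3.2}$$
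at $\omega=\omega_0$, and hence for all $\omega,\omega_0=O(c_0)$.

### Decomposition

By compactness and a partition of unity, the main term of (2.2) is a finite sum of functions
$$\lambda^{\frac{n-1}2}\int e^{i\lambda d(x,y)}a(x,y)f(y)\,dy,\tag{3.3}$$
each with $a$ supported in a fixed compact subset of some $X\times Y$ as above.

Insert a partition $1=\sum_{z\in\delta\mathbb Z^n}g_1((y-z)/\delta)$ with $g_1\in C_0^\infty$, and write $z=(\omega,s)$. Taylor's formula gives
$$\lambda d(x,z+\delta y)=\lambda\varphi(x,\omega)-y\cdot\Theta(x,\omega)/\delta+q_z(x,y),$$
where $q_z$ is bounded in $C^\infty$ for $y\in\operatorname{supp}g_1$. So (3.3) equals $\delta\sum_su^s$, a sum over $O(\delta^{-1})$ values of $s$, where
$$u^s=\sum_{\omega\in\Omega}u_\omega,\qquad u_\omega(x)=e^{i\lambda\varphi(x,\omega)}F_\omega\big(x,\Theta(x,\omega)/\delta\big),\qquad\Omega=\delta\mathbb Z^{n-1}\cap(-c_0,c_0)^{n-1},$$
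$$F_\omega(x,\xi)=\int f(z+\delta y)e^{-iy\cdot\xi}e^{iq_z(x,y)}a(x,z+\delta y)g_1(y)\,dy.$$
By Lemma 3(b), for every multi-index $\alpha$,
$$|\partial^\alpha_{x,\xi}F_\omega(x,\xi)|^2\lesssim_\alpha H(z,\delta\xi).\tag{3.4}$$

By Minkowski's inequality, it suffices to prove our upper bounds for each $u=u^s$. The $O(1)$ error in (2.2) is harmless because all the claimed upper bounds are $\gtrsim1$. Fix $s$, and on $X'$ define
$$G_\omega(x)=H\big((\omega,s),\Theta(x,\omega)\big),\qquad G=\sum_{\omega\in\Omega}G_\omega,\qquad m_\omega=\int_{X'}G_\omega\,dx.$$
Then $|u_\omega|^2\lesssim G_\omega$, and $G_\omega$ is constant on $\omega$-rays.

**Lemma 4.**

(a) *$G\lesssim D+1$ on $X'$. In particular, $\sum_\omega m_\omega\lesssim1$.*

(b) *$\int_XG_\omega G\lesssim\delta^{1-n}\kappa\,m_\omega$.*

(c) *If $\omega\ne\omega'$, then $\int_XG_\omega G_{\omega'}\lesssim\delta^{2-n}|\omega-\omega'|^{-1}m_\omega m_{\omega'}$.*

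*Proof.* (a) By (3.1) and Lemma 3(d),
$$G_\omega(x)\lesssim H(x,\nabla_x\varphi(x,\omega))+\delta^{9n}.$$
The covectors $\nabla_x\varphi(x,\omega)$, $\omega\in\Omega$, are $c\delta$-separated. Summing and using Lemma 3(a),(c) gives $G\lesssim D+1$. Finally, $\int D\lesssim1$.

(b) An $\omega$-ray that meets $X$ has length $\gtrsim1$ in $X'$. Fubini's theorem in the $\omega$-coordinates therefore gives, for any $W\ge0$,
$$\int_XG_\omega W\lesssim m_\omega\sup_\gamma\int_\gamma W\,dt,\tag{3.5}$$
where $\gamma$ runs over the intersections of $\omega$-rays with $X$.

For such $\gamma$ and $R\ge1$, the integral of $|f|^2$ over the $R\delta$-neighbourhood of $\gamma$ is $O(R^{n-1}\kappa)$. Indeed, if $R\delta$ is small, the neighbourhood is covered by $O(R^{n-1})$ tubes of width $\delta$ about unit geodesics issuing from $(\omega,s)$. Otherwise $R^{n-1}\kappa\gtrsim1$. Summing over dyadic $R$,
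$$\int_\gamma D\,dt\lesssim\delta^{1-n}\int|f(y)|^2\langle\operatorname{dist}(y,\gamma)/\delta\rangle^{1-9n}dy\lesssim\delta^{1-n}\kappa.$$
Now use (a), (3.5) and $\delta^{1-n}\kappa\gtrsim1$.

(c) The function $G_{\omega'}$ depends only on $v'=\partial_\omega\varphi(x,\omega')$. Tile $v'$-space by $\delta$-cubes $Q$. If $Q$ meets $v'(X)$, then $\{x\in X':v'\in Q\}$ has measure $\gtrsim\delta^{n-1}$. By Lemma 3(a), the sum of $\sup_QG_{\omega'}$ over these cubes is $O(\delta^{1-n}m_{\omega'})$.

Along an $\omega$-ray, $\partial_\omega\varphi(x,\omega)$ is constant, so (3.2) gives
$$(\omega-\omega')\cdot\partial_tv'\ge c|\omega-\omega'|^2.$$
Thus $v'$ stays in each $Q$ for a time $O(\delta/|\omega-\omega'|)$. Apply (3.5) with $W=G_{\omega'}$. ∎

### Rescaling

Let $\rho\ge1$ and $\theta=\rho\delta\le4c_0$. In the $\omega_0$-coordinates put
$$y=(y',y_n)=(v/\delta,\ \rho t).\tag{3.6}$$
If $\omega\in\Omega$ and $|\omega-\omega_0|\le4n\theta$, then
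$$\Theta(x,\omega)/\delta=\Theta(x,\omega_0)/\delta+\rho R(x),$$
with $R$ bounded in $C^\infty$. The first term on the right depends only on $v$, and $\delta\le\rho^{-1}$. Hence all $y$-derivatives of positive order of $\Theta(x,\omega)/\delta$ are bounded. By (3.4) and Lemma 3(a),
$$\big|\partial_y^\alpha\big(e^{-i\lambda\varphi(\cdot,\omega)}u_\omega\big)\big|\lesssim_\alpha G_\omega^{1/2},\qquad G_\omega(y)\approx G_\omega(\tilde y)\ \text{ if }|y-\tilde y|\lesssim1.\tag{3.7}$$

## 4. Proof of Theorem 1

**Proposition 5.** *If $n=2$, then $\int|u|^4\lesssim\int_XG^2$.*

*Proof.* For $\omega_1,\dots,\omega_4\in\Omega$ put
$$\Delta=\delta^{-1}\min\{|\omega_1-\omega_3|+|\omega_2-\omega_4|,\ |\omega_1-\omega_4|+|\omega_2-\omega_3|\}.$$
We claim that
$$\Big|\int u_{\omega_1}u_{\omega_2}\overline{u_{\omega_3}u_{\omega_4}}\,dx\Big|\lesssim\langle\Delta\rangle^{-3}\int_X(G_{\omega_1}G_{\omega_2}G_{\omega_3}G_{\omega_4})^{1/2}dx.\tag{4.1}$$
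The last integrand is at most $G_{\omega_1}G_{\omega_2}+G_{\omega_3}G_{\omega_4}$. When either pair is fixed, the sum of $\langle\Delta\rangle^{-3}$ over the other pair is bounded. So (4.1) implies the proposition.

The claim is trivial if all $\omega_j$ coincide. Otherwise let $\theta=\rho\delta\ge\delta$ be the diameter of $\{\omega_j\}$, and use (3.6) with $\omega_0=\omega_1$. Set
$$A=\frac{\omega_1+\omega_2-\omega_3-\omega_4}{\delta},\qquad B=\frac{(\omega_3-\omega_1)(\omega_4-\omega_1)}{\delta\theta},\qquad\Lambda=|A|+|B|.$$

We first check that $\Delta\lesssim\Lambda$. This is clear if $\delta|A|\ge\theta/4$, since $\Delta\le2\theta/\delta$. Otherwise, assume by symmetry that $|\omega_3-\omega_1|\le|\omega_4-\omega_1|$. Then
$$\theta\le2\max_j|\omega_j-\omega_1|\le2\delta|A|+4|\omega_4-\omega_1|,$$
so $|\omega_4-\omega_1|\ge\theta/8$. Hence $\Delta\le2|\omega_3-\omega_1|/\delta+|A|\le16|B|+|A|$.

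Let $\omega_5=\omega_3+\omega_4-\omega_1$ and $\varphi_j=\varphi(\cdot,\omega_j)$. The phase in (4.1) is
$$\Psi=\lambda(\varphi_2-\varphi_5)+\lambda(\varphi_1+\varphi_5-\varphi_3-\varphi_4)=Ay_1+A\rho R_1(x)+B\rho R_2(x),$$
where
$$R_1=\theta^{-1}\int_0^1\big[\partial_\omega\varphi(x,\omega_5+\sigma\delta A)-\partial_\omega\varphi(x,\omega_1)\big]d\sigma,$$
$$R_2=\int_0^1\!\!\int_0^1\partial_\omega^2\varphi\big(x,\omega_1+\sigma(\omega_3-\omega_1)+\sigma'(\omega_4-\omega_1)\big)\,d\sigma\,d\sigma'.$$
Both functions are bounded in $C^\infty$, and $\partial_tR_2\le-c$ by (3.2). Since $\partial_{y_1}=\delta\partial_v$ and $\partial_{y_2}=\rho^{-1}\partial_t$,
$$\partial_{y_1}\Psi=A+O(\theta\Lambda),\qquad\partial_{y_2}\Psi=B\,\partial_tR_2+O(|A|),\qquad|\partial_y^\alpha\Psi|\lesssim_\alpha\Lambda\quad(|\alpha|\ge1).$$
As $\theta\le2c_0$ is small, it follows that $|\nabla_y\Psi|\gtrsim\Lambda$.

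The amplitude is compactly supported in $X$. By (3.7), it and its $y$-derivatives are bounded pointwise by $C\prod_jG_{\omega_j}^{1/2}$. The Jacobian $dx/dy$ is $\delta/\rho$ times a uniformly smooth function comparable to $1$. Three integrations by parts in $y$ now give (4.1). ∎

Proposition 5 and Lemma 4(a),(b) give
$$\int|u|^4\lesssim\delta^{-1}\kappa\sum_\omega m_\omega\lesssim\lambda^{1/2}\kappa.$$
This proves $\mathrm{KN}(4,1)$.

Next let $\mathcal A(x)=\lambda\int_{B(x,\delta)}|e_\lambda|^2dV$, so that $\|\mathcal A\|_2\gtrsim\|\mathcal A\|_1\approx1$. The function $\delta^{-2}|f|^2*1_{B(0,c\delta)}$ is supported in the chart and is $O(\mathcal A)$. Its convolution with a kernel of bounded $L^1$ norm dominates $D$, so $\|D\|_2\lesssim\|\mathcal A\|_2$. Proposition 5 and Lemma 4(a) therefore give $\|e_\lambda\|_4^4\lesssim\|\mathcal A\|_2^2$. The reverse inequality follows from Cauchy–Schwarz on each ball and Fubini.

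Finally, the set of pairs $(p,\beta)$ for which (1.1) holds is convex, by Hölder's inequality. It contains $(2,0)$, $(4,1)$ and, by [S1], $(6,0)$. This proves Theorem 1. ∎

## 5. Proof of Theorem 2

Now $n\ge3$. Enclose $\Omega$ in a half-open cube $\tau_0$ centred at $0$, of side $\rho_0\delta\in[2c_0,4c_0)$, with $\rho_0$ a power of $2$. For dyadic $1\le\rho\le\rho_0$, a *$\rho$-cap* is a dyadic subcube of $\tau_0$ of side $\rho\delta$ that meets $\Omega$. We write $u_\tau$, $G_\tau$, $m_\tau$ for the sums of $u_\omega$, $G_\omega$, $m_\omega$ over $\omega\in\tau\cap\Omega$. By Cauchy–Schwarz,
$$|u_\tau|^2\lesssim\rho^{n-1}G_\tau.\tag{5.1}$$

### 5.1. The local model

Given a $\rho$-cap $\tau$, choose $\omega_0\in\tau\cap\Omega$ and use the coordinates (3.6). Consider the unit lattice cubes $\square$ in $y$ that meet the $x$-support of $a$. Let $\chi_\square$ be translates of a fixed bump function, with $\chi_\square=1$ on $\square$. If $\rho$ exceeds a fixed constant, their supports lie in $X$.

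Write $G_\omega(\square)$ for the value of $G_\omega$ at the centre $x_\square$. For $|\omega-\omega_0|\le4n\theta$, (3.7) gives $G_\omega\approx G_\omega(\square)$ on $\operatorname{supp}\chi_\square$. Also $dx\approx\delta^{n-1}\rho^{-1}dy$. Thus estimates on individual cubes may be multiplied by powers of these weights and summed over $\square$.

Taylor's formula gives
$$\lambda\big(\varphi(x,\omega_0+\theta\eta)-\varphi(x,\omega_0)\big)=\rho\,y'\cdot\eta+\rho^2Q(x,\eta),$$
$$Q(x,\eta)=\int_0^1(1-\sigma)\,\eta\cdot\partial_\omega^2\varphi(x,\omega_0+\sigma\theta\eta)\eta\,d\sigma.$$
For $|\eta|\le10n$, the $y$-derivatives of this phase of order at least two are bounded. Its $y$-gradient at $x_\square$ is $\rho\Gamma(\eta)$, where
$$\Gamma(\eta)=(\eta+\theta\partial_vQ,\ \partial_tQ)\big|_{x=x_\square}=\big(\eta,-\tfrac12\eta\cdot\mathsf A\eta\big)+O(\theta).\tag{5.2}$$
The error is $O(\theta)$ in every $C^k$ norm, and $cI\le\mathsf A\le CI$ by (3.2).

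With $\eta_\omega=(\omega-\omega_0)/\theta$ and $|\eta_\omega|\le4n$, it follows from (3.7) that
$$\tilde u_\omega:=\chi_\square e^{-i\lambda\varphi(\cdot,\omega_0)}u_\omega=e^{i\rho\Gamma(\eta_\omega)\cdot y}b_\omega(y),\qquad|\partial^\alpha b_\omega|\lesssim_\alpha G_\omega(\square)^{1/2},\tag{5.3}$$
with $\operatorname{supp}b_\omega\subset\operatorname{supp}\chi_\square$. For a cap $\sigma$ consisting of such $\omega$, put $\tilde u_\sigma=\sum_{\omega\in\sigma\cap\Omega}\tilde u_\omega$. Norms of these functions are taken with respect to $dy$.

We record two consequences. First,
$$|\rho\Gamma(\eta_\omega)-\rho\Gamma(\eta_{\omega'})|\approx|\omega-\omega'|/\delta,\tag{5.4}$$
so integration by parts and Schur's test give
$$\|\tilde u_\sigma\|_2^2\lesssim G_\sigma(\square).\tag{5.5}$$
Second, for $L\ge1$ we may cut off each $\hat b_\omega$ smoothly to $\{|\xi|\le L\}$. For every $N$, this changes $\tilde u_\sigma$ by
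$$O_N\big(L^{-N}\rho^nG_\sigma(\square)^{1/2}\big)\tag{5.6}$$
in every $L^r$, $1\le r\le\infty$. We call this *truncation at $L$*.

After a bounded linear change of variables, the surfaces (5.2) are $O(c_0)$-perturbations of the paraboloid. We use two published theorems, which hold uniformly for such surfaces.

**Decoupling** ([BD, Theorem 1.1 and §7]). Suppose $\hat F_j$ is supported in the $K^{-2}$-neighbourhood of $\Gamma(I_j)$, where the $I_j$ are distinct cubes of a grid of side $K^{-1}$. Then
$$\Big\|\sum_jF_j\Big\|_{p_c}^2\lesssim_\varepsilon K^\varepsilon\sum_j\|F_j\|_{p_c}^2.\tag{5.7}$$

**Bilinear restriction** ([T, Theorem 1.1 and the concluding remarks]). Let $r>(n+2)/n$. Suppose $\hat F_j$ is supported in the $h$-neighbourhood of $\Gamma(I_j)$, where $I_1,I_2$ are unit cubes at distance at least $1$ and $h$ is small. Then
$$\|F_1F_2\|_r\lesssim_r h\,\|F_1\|_2\|F_2\|_2.\tag{5.8}$$
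This form follows from the extension estimate by foliating the neighbourhoods with vertical translates of the surface and applying Cauchy–Schwarz. We are free to choose $c_0$ depending on $r$.

### 5.2. Weighted refined decoupling

**Proposition 6.** *For every $\rho$-cap $\tau$ and every $\varepsilon>0$,*
$$\int_X|u_\tau|^{p_c}G_\tau^{1-p_c/2}\lesssim_\varepsilon\rho^\varepsilon m_\tau.$$

*Proof.* Write $p=p_c$. Let $\mathcal D(\rho)$ be the maximum, over all $\rho$-caps, of the left side divided by $m_\tau$. By (5.1), $\mathcal D(\rho)\lesssim\rho^{n+1}$.

For large $\rho$, let $K$ be the power of $2$ in $[\rho^{1/4},2\rho^{1/4})$. Let $\sigma$ run over the $(\rho/K)$-caps in $\tau$. In the local model for $\tau$, truncate at $L=\rho/K^2\ge\rho^{1/2}/4$, rescale by $\rho$, and apply (5.7). By (5.6),
$$\|\tilde u_\tau\|_p^2\lesssim_\varepsilon\rho^{2\varepsilon/p}\Big(\sum_\sigma\|\tilde u_\sigma\|_p^2+G_\tau(\square)\Big).$$
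Since $G_\tau=\sum_\sigma G_\sigma$, Hölder's inequality gives
$$\sum_\sigma\|\tilde u_\sigma\|_p^2\le G_\tau(\square)^{1-2/p}\Big(\sum_\sigma\|\tilde u_\sigma\|_p^p\,G_\sigma(\square)^{1-p/2}\Big)^{2/p}.$$
Combine these, raise to the power $p/2$, multiply by $G_\tau(\square)^{1-p/2}$, and sum over $\square$. The result is
$$\int_X|u_\tau|^pG_\tau^{1-p/2}\lesssim_\varepsilon\rho^\varepsilon\Big(\sum_\sigma\int_X|u_\sigma|^pG_\sigma^{1-p/2}+m_\tau\Big).$$
Hence $\mathcal D(\rho)\le C_\varepsilon\rho^\varepsilon(\mathcal D(\rho/K)+1)$, with $\rho/K\le\rho^{3/4}$.

Induction gives $\mathcal D(\rho)\le C'_\varepsilon\rho^{5\varepsilon}$. The inductive step closes once $\rho^{\varepsilon/4}\ge2C_\varepsilon$, and the trivial bound covers smaller $\rho$. ∎

### 5.3. Pairs of caps

Call two cubes adjacent if their closures meet. For $\rho$-caps with $\rho<\rho_0$, write $\tau\sim\tau'$ if their parents are adjacent and either $\rho=1$ or $\tau,\tau'$ are not adjacent. Each cap has $O(1)$ partners, and each point of $\Omega\times\Omega$ lies in exactly one product $\tau\times\tau'$ with $\tau\sim\tau'$. Thus
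$$u^2=\sum_\rho B_\rho,\qquad B_\rho=\sum_{\rho\text{-caps }\tau\sim\tau'}u_\tau u_{\tau'}.\tag{5.9}$$
For each such pair put
$$J=(G_\tau G_{\tau'})^{1/2},\qquad W=W_{\tau,\tau'}=|u_\tau u_{\tau'}|+J,\qquad m=m_\tau+m_{\tau'},\qquad E=\int_XJ^2.$$

**Lemma 7.** *For every $\varepsilon>0$,*
$$\int_XW^{1+\frac2{n-1}}J^{-\frac2{n-1}}\lesssim_\varepsilon\rho^\varepsilon m,\tag{5.10}$$
$$\int_XWJ\lesssim E,\tag{5.11}$$
$$\int_XW^{1+\frac2n}J^{1-\frac2n}\lesssim_\varepsilon\rho^{1-\frac2n+\varepsilon}E,\tag{5.12}$$
$$E\lesssim\delta^{1-n}\min\{\kappa,\rho^{-1}\}\,m.\tag{5.13}$$

*Proof.* Summing Lemma 4(b) over $\omega\in\tau$ gives $E\lesssim\delta^{1-n}\kappa m$, which is (5.13) when $\rho=1$. If $\rho>1$, then $\operatorname{dist}(\tau,\tau')\ge\rho\delta$. Lemma 4(c) then gives $E\lesssim\delta^{1-n}\rho^{-1}m_\tau m_{\tau'}$, and $m_{\tau'}\lesssim1$. This proves (5.13).

The other three inequalities are trivial with $J$ in place of $W$, so we may replace $W$ by $|u_\tau u_{\tau'}|$. By (5.1) we may also assume that $\rho$ is large. Then (5.10) follows from Cauchy–Schwarz and Proposition 6.

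In the local model for $\tau$, (5.5) gives $\|\tilde u_\tau\tilde u_{\tau'}\|_1\lesssim J(\square)$. Multiply by $J(\square)$ and sum over $\square$ to obtain (5.11).

For (5.12), truncate at $L=\rho^{\varepsilon'}$ with $\varepsilon'>0$ small, rescale by $\rho$, and apply (5.8) with $h=L/\rho$. By (5.5) and (5.6), for $r>1+2/n$,
$$\|\tilde u_\tau\tilde u_{\tau'}\|_{L^r(\square)}\lesssim\rho^{\,n-1-n/r+\varepsilon'}J(\square).$$
Take $r$ close to $1+2/n$ and use Hölder's inequality on the unit cube. Since $(n-1)(1+\frac2n)-n=1-\frac2n$, we get
$$\int_\square|u_\tau u_{\tau'}|^{1+2/n}dy\lesssim_\varepsilon\rho^{1-2/n+\varepsilon}J(\square)^{1+2/n}.$$
Multiply by $J(\square)^{1-2/n}$ and sum over $\square$. ∎

The next lemma is the orthogonality argument of [TVV], with the tails included.

**Lemma 8.** *For $1\le r\le2$,*
$$\int|B_\rho|^r\lesssim\sum_{\rho\text{-caps }\tau\sim\tau'}\int_XW_{\tau,\tau'}^r.$$

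*Proof.* Use the local model for the top cube $\tau_0$, and fix $\square$. Put $k_\omega=\rho_0\Gamma(\eta_\omega)$. Index the pairs $\tau\sim\tau'$ by $j$. Let $F_j=\tilde u_\tau\tilde u_{\tau'}$, and let $\xi_j=2k_\omega$ for some $\omega\in\tau\cap\Omega$.

By (5.3) and (5.4), $F_j$ is a sum of terms $e^{i(k_\omega+k_{\omega'})\cdot y}b_\omega b_{\omega'}$ with $|k_\omega+k_{\omega'}-\xi_j|\le C_0\rho$. Also, for $R\ge1$, any ball of radius $R\rho$ contains $\xi_j$ for at most $O(R^n)$ indices $j$.

Take a smooth Littlewood–Paley decomposition $F_j=\sum_{l\ge0}F_{j,l}$ centred at $\xi_j$. Here $\hat F_{j,l}$ is supported in $|\xi-\xi_j|\le2^{l+2}C_0\rho$, and for $l\ge1$ also in $|\xi-\xi_j|\ge2^lC_0\rho$. Then $\|F_{j,0}\|_r\lesssim\|F_j\|_r$. For $l\ge1$, (5.3) gives
$$\|F_{j,l}\|_r\lesssim(2^l\rho)^{-2n}\sum_{\omega\in\tau,\ \omega'\in\tau'}\big(G_\omega(\square)G_{\omega'}(\square)\big)^{1/2}\lesssim2^{-2nl}J_j(\square).$$

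Fix $l$, and let $\Pi_j$ be a smooth Fourier cutoff equal to $1$ on $B(\xi_j,2^{l+2}C_0\rho)$ and supported in the doubled ball. The map $(h_j)\mapsto\sum_j\Pi_jh_j$ has norm $O(1)$ from $\ell^1L^1$ to $L^1$. By Plancherel it has norm $O(2^{nl})$ from $\ell^2L^2$ to $L^2$. Interpolation gives
$$\Big\|\sum_jF_{j,l}\Big\|_r\lesssim2^{nl}\Big(\sum_j\|F_{j,l}\|_r^r\Big)^{1/r}.$$
Summing over $l$ yields $\|\sum_jF_j\|_r^r\lesssim\sum_j(\|F_j\|_r^r+J_j(\square)^r)$. Now sum over $\square$. ∎

### 5.4. Conclusion

Define
$$(\nu_1,\mu_1)=\Big(\frac2{n+1},\ 0\Big),\qquad(\nu_2,\mu_2)=\Big(\frac{2n}{n^2-n+2},\ 1-\frac2n\Big).$$
Then $0<\nu_j<1$, $p_j=2+2\nu_j$, and
$$(1-\nu_1)\frac2{n-1}=\nu_1,\qquad(1-\nu_2)\frac2{n-1}=\nu_2\Big(1-\frac2n\Big).$$
Apply Hölder's inequality with weight $1-\nu_j$ on (5.10), and weight $\nu_j$ on (5.11) if $j=1$ or on (5.12) if $j=2$. The displayed identities say that the powers of $J$ cancel. Together with (5.13), this gives
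$$\int_XW^{1+\nu_j}\lesssim_\varepsilon\rho^\varepsilon\big(\delta^{1-n}\rho^{\mu_j}\min\{\kappa,\rho^{-1}\}\big)^{\nu_j}\,m.$$

At each scale, the sum of $m$ over all pairs is $O(1)$ by Lemma 4(a). With $r=1+\nu_j$, Lemma 8 and (5.9) give
$$\|u\|_{p_j}^2\le\sum_\rho\|B_\rho\|_r\lesssim_\varepsilon\sum_{\rho\ \mathrm{dyadic}}\Big[\rho^\varepsilon\big(\delta^{1-n}\rho^{\mu_j}\min\{\kappa,\rho^{-1}\}\big)^{\nu_j}\Big]^{1/r}.$$
If $0<\varepsilon<(1-\mu_j)\nu_j$, the terms increase geometrically for $\rho\le\kappa^{-1}$ and decrease geometrically afterwards. Therefore
$$\|u\|_{p_j}^{p_j}\lesssim_\varepsilon\delta^{(1-n)\nu_j}\,\kappa^{(1-\mu_j)\nu_j-\varepsilon}.$$
Here $\delta^{(1-n)\nu_j}=\lambda^{(n-1)(p_j-2)/4}$, and
$$(1-\mu_1)\nu_1=\frac2{n+1}=\beta^*(p_1),\qquad(1-\mu_2)\nu_2=\frac4{n^2-n+2}=\beta^*(p_2).$$
So $\mathrm{KN}(p_j,\beta^*(p_j)-\varepsilon)$ holds for $j=1,2$. Convexity, together with $\mathrm{KN}(2,0)$ and $\mathrm{KN}(p_c,0)$, gives $\mathrm{KN}(p,\beta)$ for all $\beta<\beta_n(p)$.

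Finally, $\beta_n$ is concave. It agrees with $\frac12(p_c-p)$ at $p=2n/(n-1)$ and at $p=p_c$, and exceeds it at $p_2$. Hence it exceeds it on the whole open interval between those two points. This gives (1.2) and proves Theorem 2. ∎

## 6. Sharpness

On a flat torus, a normalized plane wave has $\|e_\lambda\|_p\approx1$ and $\kappa\approx\lambda^{-(n-1)/2}$. So (1.1) forces $\beta\le(p-2)/2$. In particular, (1.2) fails for $p<2n/(n-1)$.

On $S^n$, a normalized zonal harmonic satisfies $|e_\lambda|^2\lesssim(\lambda^{-1}+r)^{1-n}$, where $r$ is the distance to the nearer pole. It also satisfies $|e_\lambda|\gtrsim\lambda^{(n-1)/2}$ for $r\le c/\lambda$. Integrating these bounds gives
$$\kappa\lesssim\lambda^{-1/2}\log\lambda,\qquad\|e_\lambda\|_p^p\gtrsim\lambda^{(n-1)p/2-n}.$$
So (1.1) forces $\beta\le\frac{n-1}2(p_c-p)$. Together, the two examples show that $\beta\le\beta^*(p)$ is necessary.
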